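\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bu}{\mathbf{u}}\newcommand{\bv}{\mathbf{v}}\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}\newcommand{\by}{\mathbf{y}}\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}\newcommand{\bb}{\mathbf{b}}\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}\newcommand{\bff}{\mathbf{f}}\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}\newcommand{\bm}{\mathbf{m}}\newcommand{\bn}{\mathbf{n}}
\newcommand{\bq}{\mathbf{q}}\newcommand{\bF}{\mathbf{F}}\newcommand{\bG}{\mathbf{G}}
\newcommand{\bI}{\mathbf{I}}\newcommand{\bQ}{\mathbf{Q}}\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}\newcommand{\bT}{\mathbf{T}}\newcommand{\bU}{\mathbf{U}}
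\newcommand{\bV}{\mathbf{V}}\newcommand{\bW}{\mathbf{W}}\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\R}{\mathbb{R}}\newcommand{\T}{\mathbb{T}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Drag Without Skin Friction]{Drag Without Skin Friction:\\ Inviscid Limits That Leave d'Alembert's Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth solutions of the three-dimensional Navier--Stokes equations with no-slip boundary condition whose inviscid limit starts from d'Alembert's potential flow and yet exerts drag. The body is fixed, convex and as close to a ball as desired. It is smooth except at one point, where its curvature diverges like a power of a logarithm. As in Kato's formulation of the inviscid limit, the initial data converge in $L^2$ and the body forces tend to zero in $L^1_tL^2_x$. The solutions converge strongly to a weak Euler solution that differs from the potential flow at every positive time. Energy dissipation persists in the limit, and after a finite time the drag equals any prescribed positive constant. The skin friction vanishes identically, so neither Kato's criterion nor that of Quan and Eyink extends to this body. For every smooth body we obtain the same conclusions with a limit that leaves the potential flow at $t=-\infty$.

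\smallskip
\noindent\textbf{Keywords}: d'Alembert paradox, inviscid limit, weak-strong uniqueness, anomalous dissipation, form drag
\end{abstract}
\maketitle

\section{Introduction}

A body moving steadily through an ideal fluid in irrotational motion feels no drag, while the measured drag coefficients of bluff bodies show no tendency to vanish as the Reynolds number grows. In mathematical terms, the question is whether Navier--Stokes solutions that start near the potential flow remain near it as the viscosity $\nu$ tends to zero. Kato \cite{Kato} formulated the inviscid limit in the energy class, with initial data converging in $L^2$ and body forces converging in $L^1_tL^2_x$. He proved that, in a smooth bounded domain, convergence to a smooth Euler solution is equivalent to vanishing dissipation in a wall layer of width $\nu$. Bardos \& Titi \cite{BT} and Kelliher \cite{Kel} gave criteria in terms of the skin friction. Quan \& Eyink \cite{QE} treated flow past a smooth body and showed that a strong inviscid limit with potential initial data remains potential if the integrated streamwise skin friction vanishes. They expect the actual limit to be different: a dissipative weak Euler solution with drag, which shares its initial data with the potential flow. See also \cite{EQ,CB}.

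We know of no published example of this scenario. Convergence holds for short times under assumptions of analyticity \cite{SC,Mae}, and the known instabilities of Prandtl layers \cite{GN} carry vanishing energy. Convex integration \cite{DLS} produces admissible weak Euler solutions that separate from a wall \cite{BSW,VY}, but does not exhibit them as viscous limits. In the periodic examples of anomalous dissipation in \cite{BDL,Che,CP}, the body force survives in the limit. Hoffman \& Johnson \cite{HJ} have argued, from linearized analysis and computation, that drag originates in an instability of the potential flow itself and needs no friction at the wall.

Our purpose is to realize the scenario of \cite{QE} in Kato's class. The body in our main result, Theorem \ref{thm:main}, is convex and has no edge or corner. Its boundary is $C^{1,\alpha}$ for every $\alpha<1$, and is $C^\infty$ except at one point $\bx_0$, near which the curvature grows like $|\log|\bx-\bx_0||^\beta$. Any $\beta>1$ is allowed. The inviscid limit exists strongly, leaves the potential flow immediately, dissipates energy, and settles to any prescribed drag. All of this drag is due to pressure. Theorem \ref{thm:smooth} gives the same picture for every smooth body, including the sphere, if the flow is allowed an unbounded time to develop.

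These results fall short of the full problem in two respects. They do not decide the inviscid limit on a fixed time interval for a $C^\infty$ body, where failure requires skin friction. They also use chosen perturbations, including a body force that tends to zero in $L^1_tL^2_x$ but is not identically zero. We claim no smallness of this force in stronger norms.

The mechanism is as follows. Small-scale fluctuations gain energy from the strain of the potential flow, and by the Josephson--Anderson relation \cite{Eyi} this gain is exactly the work done against drag. If the fluctuations are kept where the strain is largest and are suitably oriented, their energy grows at a rate comparable to that strain. Near $\bx_0$ the rate is large enough for growth from zero in finite time. The main difficulty is to position and orient the fluctuations with a vanishing force, which can supply no energy. For this we show that any two plane waves of equal energy can be converted into one another by an arbitrarily small force. Controllability of this kind was discovered by Shnirelman \cite{Shn} for planar flows. Our proof combines passive transport, the Orr mechanism \cite{Orr} and the central limit theorem. We also use the two-scale expansions of \cite{MPP,Chv}, the Mikado flows of \cite{DS}, the splitting of a stress in time as in \cite{CL}, and the transport of energy by third moments as in \cite{Ise}.

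The results are stated in the next section and proved in the three that follow.

\section{Statement of the Main Results}

Let $B\subset\R^3$ be a compact body with connected exterior $\Omega=\R^3\setminus B$, and let $\bn$ be the unit normal pointing into $\Omega$. We consider bodies with $C^\infty$ boundary and, for $\beta>1$, the body
\begin{equation}\label{body}
B_\beta=\{r\omega:\ \omega\in S^2,\ 0\le r\le\rho(\omega)\},\qquad \rho(\omega)=1-\varsigma\, g_\beta(|\omega-\be_3|),
\end{equation}
where $g_\beta(d)=d^2(3\beta-\log d)^\beta$ and $\varsigma>0$ is any sufficiently small constant. Its boundary is smooth except at $\bx_0=\be_3$. Since $g_\beta$ is convex and increasing on $[0,2]$, the spherical Hessian of $1/\rho$ is bounded below by $-C\varsigma$. Thus $|\bx|/\rho(\bx/|\bx|)$ is a convex function, and $B_\beta$ is convex.

We write $\|\cdot\|$ and $\|\cdot\|_1$ for the norms of $L^2(\Omega)$ and $L^1(\Omega)$, using the Frobenius norm on matrices. Let $H$ be the space of divergence-free $L^2$ fields tangent to $\partial B$. The orthogonal projection $\PP$ onto $H$ annihilates exactly the square-integrable gradients \cite{Gal}. The velocity at infinity is $\bV=\be_1$. The potential flow is $\bu_\phi=\nabla\phi$, where $\Delta\phi=0$ in $\Omega$, $\partial_n\phi=0$ on $\partial B$, and $\phi-x_1\to0$ at infinity. It is a steady Euler solution without drag, and $\nabla^k(\bu_\phi-\bV)=O(|\bx|^{-3-k})$.

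The Navier--Stokes equations are
\begin{equation}\label{NS}
\partial_t\bu+\bu\cdot\nabla\bu+\nabla p=\nu\Delta\bu+\bff,\qquad \dv\bu=0,\qquad \bu|_{\partial B}=0,
\end{equation}
with $\bff(t)\in H$. We call a solution \emph{frictionless} if $\bu$ vanishes in a neighborhood of $B$ and $\bu-\bV$ is smooth in time with values in $H^k(\R^3)$ for all $k$. Its skin friction is zero, and its drag is
\[
\cF^\nu(t)=-\int_{\partial B}p\,\bV\cdot\bn\,dS .
\]

\begin{proposition}\label{prop:JA}
For a frictionless solution, $\bw=\bu-\bu_\phi$ satisfies
\begin{equation}\label{JA}
\frac{d}{dt}\frac12\|\bw\|^2+\nu\|\nabla\bu\|^2-\int_\Omega\bff\cdot\bw\,dV=\cF^\nu=-\int_\Omega\nabla\bu_\phi:\bw\otimes\bw\,dV .
\end{equation}
\end{proposition}
\begin{proof}
Extend $p$ into $B$ as an $H^1_{\rm loc}$ function. Since $\bu-\bV$ is divergence-free on $\R^3$, we have $\int_\Omega\nabla p\cdot(\bu-\bV)=\int_B\bV\cdot\nabla p=-\cF^\nu$. Multiplying \eqref{NS} by $\bu-\bV$ gives the first equality, because the gradient $\bu_\phi-\bV$ is orthogonal to $\bw$ and to $\bff$. It is also orthogonal to $\Delta\bu\in H$, and multiplying \eqref{NS} by $\bw$ gives the second.
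\end{proof}

\subsubsection{Prior work and mean flows}
The second equality in \eqref{JA} is the Josephson--Anderson relation \cite{Eyi} without its skin friction term. The proof of weak-strong uniqueness in \cite{QE} applies Gr\"onwall's inequality to the inviscid form of this balance. In our setting that argument gives
\begin{equation}\label{gronwall}
\|\bw(t)\|\le\Big(\|\bw(0)\|+\int_0^t\|\bff\|\,dt'\Big)\exp\big(t\|\nabla\bu_\phi\|_{L^\infty}\big).
\end{equation}
We shall use the same balance to produce growth. The limits we seek are the following.

\begin{definition}\label{def:limit}
Let $I=[0,\infty)$ or $I=\R$. A field $\bu\in\bu_\phi+C(I;H)$ is a \emph{frictionless inviscid limit}, with drag $\cF$ and dissipation rate $\cD$, if for all small $\nu>0$ there are frictionless solutions $(\bu^\nu,\bff^\nu)$ of \eqref{NS} on intervals $I_\nu=[t_\nu,t'_\nu]$ increasing to $I$, with $t_\nu=0$ if $I=[0,\infty)$, such that as $\nu\to0$:
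\begin{enumerate}[(a)]
\item $\|\bu^\nu(t_\nu)-\bu_\phi\|+\int_{I_\nu}\|\bff^\nu\|\,dt\to0$;
\item $\bu^\nu=0$ within distance $\sqrt\nu$ of $B$;
\item $\sup_{t\in I_\nu}\|\bu^\nu(t)-\bu(t)\|\to0$;
\item $\int_J(\cF^\nu-\cF)\,dt\to0$ and $\int_J(\nu\|\nabla\bu^\nu\|^2-\cD)\,dt\to0$, uniformly over intervals $J\subset I_\nu$.
\end{enumerate}
\end{definition}

By (a) and (c), such a limit is a weak solution of the unforced Euler equations. We obtain these limits from mean flows driven by a Reynolds stress.

\begin{definition}\label{def:reynolds}
A \emph{stress} is a smooth symmetric tensor field $\bS$ on $\Omega\times I$ which, on each compact time interval, is a limit of smooth symmetric fields with compact support in $\Omega$ in the norm
\begin{equation}\label{norm}
\sup_t\big(\|\bS\|_1+\|\bS\|+\|\dv\bS\|\big).
\end{equation}
An \emph{impulse density} is a field $\bm$ that vanishes on $B$ and belongs to $C^\infty(I;H^k(\R^3))$ for all $k$. A \emph{Reynolds flow} is a pair $(\bv,\bS)$, where $\bS$ is a stress, $\bw:=\bv-\bu_\phi=\PP\bm$ for an impulse density $\bm$, and
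\begin{equation}\label{reynolds}
\partial_t\bv+\PP(\bv\cdot\nabla\bv+\dv\bS)=0 .
\end{equation}
Its drag is $\cF=-\int_\Omega\nabla\bu_\phi:(\bw\otimes\bw+\bS)\,dV$.
\end{definition}

\begin{theorem}\label{thm:realize}
Let $(\bv,\bS)$ be a Reynolds flow on $I$ with drag $\cF$. Suppose that $E\in C^\infty(I)$ tends to zero at the left end of $I$ and satisfies, in the interior of $I$,
\begin{equation}\label{budget}
E'\le\cF,\qquad E>\tfrac12\|\bw\|^2+3\|\bS\|_1 .
\end{equation}
Then there is a frictionless inviscid limit $\bu$ with drag $\cF$, dissipation rate $\cF-E'$, and $\frac12\|\bu(t)-\bu_\phi\|^2=E(t)$ for all $t\in I$.
\end{theorem}

\subsubsection{Main theorem statement}
Our main result is that the inviscid limit to d'Alembert's flow fails for the body \eqref{body}.

\begin{theorem}\label{thm:main}
Let $B=B_\beta$ with $\beta>1$, and let $\cF_*>0$ and $0<\theta<1$. There is a frictionless inviscid limit $\bu$ on $[0,\infty)$ with $\bu(0)=\bu_\phi$ such that, for every $t>0$,
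\[
\bu(t)\ne\bu_\phi,\qquad \lim_{\nu\to0}\int_0^t\cF^\nu\,dt'>0,\qquad \lim_{\nu\to0}\nu\int_0^t\|\nabla\bu^\nu\|^2\,dt'>0 .
\]
Moreover, $\cF(t)=\cF_*$ and $\cD(t)=\theta\cF_*$ for all sufficiently large $t$.
\end{theorem}

\begin{remark}
By (b), both the skin friction and the dissipation in Kato's layer are exactly zero. Thus the hypotheses on the wall layer in \cite{Kato,BT,Kel,QE} hold in their strongest form, and convergence to the potential flow still fails. That flow is smooth in $\bar\Omega\setminus\{\bx_0\}$ and H\"older continuous on $\bar\Omega$ with every exponent below one. Our solutions converge in $C_tL^2_x$; we do not assert the $L^3$ convergence assumed in \cite{QE}.
\end{remark}

For a smooth body, \eqref{gronwall} forbids a frictionless departure from $\bu_\phi$ in finite time. A departure from $t=-\infty$ always occurs.

\begin{theorem}\label{thm:smooth}
Let $B$ be any smooth body, and let $\cF_*>0$ and $0<\theta<1$. There is a frictionless inviscid limit $\bu$ on $\R$ such that $\|\bu(t)-\bu_\phi\|\to0$ exponentially as $t\to-\infty$, while $\cF(t)=\cF_*$ and $\cD(t)=\theta\cF_*$ for all sufficiently large $t$.
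\end{theorem}

\begin{remark}
Consequently, at all small viscosities, a perturbation of size $\epsilon$ can bring about the drag $\cF_*$ within a time $C|\log\epsilon|$. By \eqref{gronwall} this order is optimal for frictionless solutions. The intervals in our proof have the form $I_\nu=[-k,k^2]$, so the mean drag over $I_\nu$ tends to $\cF_*$. As $\cF_*$ is arbitrary, no upper bound on the drag coefficient of a smooth body can be both uniform in $\nu$ and stable under the perturbations (a).
\end{remark}

\section{Proof of Theorem \ref{thm:realize}}

We first make the stress small by convex integration, without changing the drag. We then replace the remaining stress by oscillations that solve \eqref{NS} with a small force.

\subsection{Lemmas on the domain}
For a smooth body, all statements about $\bx_0$ are to be omitted.

\begin{lemma}\label{lem:reg}
Let $\bv=\bu_\phi-\bV$, or let $\bv=\PP\bm$ for an impulse density $\bm$. Then $\bv$ belongs to every $H^k$ outside any neighborhood of $\bx_0$, and
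\[
\bv\in C^{1/2}(\bar\Omega),\qquad |\nabla\bv|\le C|\bx-\bx_0|^{-1/2}\ \text{ near }\bx_0 .
\]
The bounds for $\PP\bm$ are linear in Sobolev norms of $\bm$.
\end{lemma}
\begin{proof}
We have $\PP\bm=\bm+\nabla q$, where $\Delta q=-\dv\bm$ and $\partial_nq=0$. The potential $\phi$ solves the same problem with $\bm=0$. All assertions but the pointwise gradient bound are the standard $L^2$ and Schauder estimates for the Neumann problem, the boundary being of class $C^{1,1/2}$ \cite{Lie}. Let $\tilde q$ be $q$ minus its first-order Taylor polynomial at $\bx_0$. Where $|\bx-\bx_0|\asymp r$ we have $\tilde q=O(r^{3/2})$, and the $k$th derivatives of $\partial_n\tilde q=-\nabla q(\bx_0)\cdot(\bn-\bn(\bx_0))$ are $O(r^{1/2-k})$. After dilation by $1/r$ this part of the boundary is uniformly smooth, and the $C^{2,1/2}$ estimate gives $\nabla^2q=O(r^{-1/2})$.
\end{proof}

In particular these fields lie in $H^1\cap L^\infty$. This justifies the integrations in Proposition \ref{prop:JA}. Multiplying \eqref{reynolds} by $\bw$ gives, in the same way,
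\begin{equation}\label{meanenergy}
\frac{d}{dt}\frac12\|\bw\|^2=\cF+\int_\Omega\bS:\nabla\bv\,dV .
\end{equation}

In a collar of the wall we use coordinates $(\ell,\omega)$ with $dV=d\ell\,d\omega$ and $\partial B=\{\ell=0\}$. For $B_\beta$ they are given by $\bx=(3\ell+\rho(\omega)^3)^{1/3}\omega$, and we put $\varpi=|\omega-\be_3|^{-1/2}$. For a smooth body, $\omega$ is the nearest point of $\partial B$, $\ell$ is a reparametrization of the distance, and $\varpi=1$. In both cases $\varpi\in L^2(d\omega)$, and the second derivatives of the coordinate map are $O(\varpi)$. By Lemma \ref{lem:reg}, the components $(v^\ell,v^\omega)$ of $\bu_\phi$ or of $\PP\bm$ are bounded and have first derivatives $O(\varpi)$. Since these fields are tangent to the wall,
\begin{equation}\label{normal}
|v^\ell|\le C\varpi\ell .
\end{equation}

\begin{lemma}\label{lem:cut}
Let $\bv=\PP\bm$ or $\bv=\bu_\phi+\PP\bm$ on a compact time interval, where the impulse density $\bm$ is only required to be continuous and piecewise smooth in time. There are uniformly bounded divergence-free fields $\bv_i$, vanishing near $B$, with $\nabla\bv_i$ in every $H^k$ and with the same time regularity, such that
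\[
\bv_i-\bv,\qquad \partial_t(\bv_i-\bv),\qquad \bv_i\cdot\nabla\bv_i-\bv\cdot\nabla\bv
\]
tend to zero in $L^\infty_tL^2_x$, and $\bv_i\to\bv$ with all derivatives on compact subsets of $\Omega$.
\end{lemma}
\begin{proof}
Choose a smooth increasing function $\eta(\ell)$, equal to $0$ for $\ell\le\delta$ and to $\ell$ for $\ell\ge2\delta$, with $\eta'\le C$ and $|\eta''|\le C/\delta$. In the collar replace $\bv$ by the field $\bv_\delta$ with components
\[
\big(v^\ell(\eta(\ell),\omega),\ \eta'(\ell)\,v^\omega(\eta(\ell),\omega)\big).
\]
It is divergence-free and vanishes for $\ell\le\delta$. Both $\bv_\delta$ and $\partial_t\bv_\delta$ are bounded uniformly in $\delta$. In $\bv_\delta\cdot\nabla\bv_\delta$ the factor $\eta''$ is multiplied by $v^\ell$, so \eqref{normal} gives $|\bv_\delta\cdot\nabla\bv_\delta|\le C\varpi$ for $\ell\le2\delta$. The three differences are therefore $O(\delta^{1/2})$ in $L^2$. For fixed $\delta$, the field $\bv_\delta$ is uniformly continuous and $\nabla\bv_\delta\in C_tL^2_x$. A sufficiently fine mollification in space finishes the proof.
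\end{proof}

Applying this lemma to $\bw=\PP\bm$ and cutting off at a large radius shows that $\bw\otimes\bw$ is a stress. Next we need a compactly supported inverse of the divergence; compare \cite{IO}.

\begin{lemma}\label{lem:div}
Let $K\subset\Omega$ be compact. On smooth fields $\bh$ supported in $K$ and orthogonal to all rigid motions, there is a linear operator $\mathcal R$ such that $\mathcal R\bh$ is smooth, symmetric and supported in a fixed compact subset of $\Omega$, with $\dv\mathcal R\bh=\bh$ and $\|\mathcal R\bh\|\le C\|\bh\|_{H^{-1}}$. It preserves smooth dependence on time.
\end{lemma}
\begin{proof}
Take a smooth connected open set $O$ with $K\subset O\Subset\Omega$. Korn's inequality and the Riesz representation theorem give a symmetric $\bT\in L^2(O)$, linear in $\bh$, whose extension by zero satisfies $\dv\bT=\bh$ and $\|\bT\|\le C\|\bh\|_{H^{-1}}$. Let $\eta$ be a radial mollifier supported in a small ball. By Newton's theorem, $\delta_0-\eta=\Delta k$ for some $k$ supported in that ball. With $\ba=k*\bh$, put $\mathcal R\bh=\eta*\bT+\nabla\ba+\nabla\ba^\top-(\dv\ba)\bI$.
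\end{proof}

\subsection{Reduction of the stress}
We use the following result of Daneri \& Sz\'ekelyhidi \cite[Lemma 2.3]{DS}. For a compact set $\mathcal N$ of positive definite matrices there is a smooth field $\mathbf M(\bR,\by)$ on $\mathcal N\times\T^3$ such that $\dv_\by\mathbf M=0$, $\mathbf M\cdot\nabla_\by\mathbf M=0$, and the means in $\by$ of $\mathbf M$ and $\mathbf M\otimes\mathbf M$ are $0$ and $\bR$. Here $\T=\R/\mathbb Z$.

\begin{lemma}\label{lem:CI}
Let $(\bv,\bS)$ and $E$ satisfy \eqref{budget}, and put $\Gamma=E-\frac12\|\bw\|^2$. Let $J$ be a compact interval in the interior of $I$ and let $\epsilon>0$. There is a Reynolds flow $(\bv',\bS')$ with the same drag which satisfies \eqref{budget} with the same $E$, and for which $\Gamma'\le\epsilon$ on $J$ and $\|\bv'-\bv\|^2\le2\Gamma$ on $I$. Here $\Gamma'=E-\frac12\|\bv'-\bu_\phi\|^2$.
\end{lemma}
\begin{proof}
Let $0\le\vartheta(t)\le1$ be smooth, equal to one on $J$, and supported inside a compact interval $J'$ in the interior of $I$. Choose $\eta>0$ with $5\eta\le\epsilon$ and $\Gamma>3\|\bS\|_1+8\eta$ on $J'$. On $J'$ take a compactly supported stress $\tilde\bS$ with $\|\bS-\tilde\bS\|_1\le\eta$, and take $\chi\in C_c^\infty(\Omega)$ equal to one on its support. Put
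\[
\bR=\tilde\bS+\pi\bI,\qquad \pi=(|\tilde\bS|^2+\eta_1^2)^{1/2}+c(t).
\]
For $c=0$ and small $\eta_1>0$ we have $\frac12\int\chi^2\tr\bR\le3\|\bS\|_1+4\eta$. So there is a smooth $c(t)>0$ for which $\frac12\int\chi^2\tr\bR=\Gamma-4\eta$, and $\bR$ is positive definite.

Let $\Phi$ be the inverse flow map on $J'$ of a smooth compactly supported field that equals $\bv$ near $\supp\chi$. Define
\[
\bz_0(\bx,t,\by)=\vartheta\chi\,(D\Phi)^{-1}\mathbf M\big(D\Phi\,\bR\,D\Phi^\top,\by\big),\qquad
\bz=\lambda^{-2}\curl\curl\big[\bZ(\bx,t,\lambda\Phi)\big],
\]
where $\bZ$ is the solution with zero mean in $\by$ of $-|D\Phi^\top\nabla_\by|^2\bZ=\bz_0$. As $\lambda\to\infty$, $\bz=\bz_0(\bx,t,\lambda\Phi)+O(\lambda^{-1})$. Uniformly in time, $\bz\rightharpoonup0$ and $\bz\otimes\bz\rightharpoonup\vartheta^2\chi^2\bR$. Consider
\[
\bh=\partial_t\bz+\dv\big(\bv\otimes\bz+\bz\otimes\bv+\bz\otimes\bz-\vartheta^2\chi^2\bR\big).
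\]
Its terms of order $\lambda$ vanish, because $\Phi$ is transported by $\bv$ and $\mathbf M\cdot\nabla_\by\mathbf M=0$. Thus $\bh$ is bounded. Since $\partial_t\bz$ is the double curl of a field of size $O(\lambda^{-1})$, the field $\bh$ is orthogonal to rigid motions and tends to zero weakly, hence in $H^{-1}$, uniformly in time. Put
\[
\bv'=\bv+\bz,\qquad \bS'=\bS-\vartheta^2\tilde\bS-\mathcal R\bh .
\]
Then
\[
\partial_t\bz+\dv(\bv'\otimes\bv'-\bv\otimes\bv+\bS'-\bS)=\nabla(\vartheta^2\chi^2\pi),
\]
so $(\bv',\bS')$ is a Reynolds flow. All terms in this identity have compact support in $\Omega$. Multiplying it by $\bu_\phi$, and using that $\bz$ is orthogonal to $\nabla\phi$ and $\nabla|\bu_\phi|^2$, shows that the drag is unchanged. Finally, on $J'$,
\begin{gather*}
\Gamma'=(1-\vartheta^2)\Gamma+4\eta\vartheta^2+o(1),\qquad \|\bz\|^2=2\vartheta^2(\Gamma-4\eta)+o(1),\\
\|\bS'\|_1\le(1-\vartheta^2)\|\bS\|_1+\eta\vartheta^2+o(1).
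\end{gather*}
Nothing changes outside $J'$, so the assertions hold for large $\lambda$.
\end{proof}

\subsection{Conversion of plane waves}
In this subsection all vector fields on $\R^3$ are divergence-free, have zero mean, and are periodic with respect to some lattice. We write $\|\cdot\|_*$ for the root mean square. A \emph{plane wave} is a field $\bW(\bk\cdot\by)$ whose profile $\bW:\T\to\bk^\perp$ has zero mean.

A \emph{cell flow} is a continuous field $\bU(\by,s)$, $0\le s\le\tau$, together with a pressure $P$, such that $[0,\tau]$ is a finite union of closed intervals on each of which $\bU$ and $P$ are smooth and periodic. The lattice may change from one interval to the next. The force and the cost of a cell flow are
\[
\bF=\partial_s\bU+\bU\cdot\nabla\bU+\nabla P,\qquad \int_0^\tau\|\bF\|_*\,ds .
\]
Let $d(\ba,\bb)$ be the infimum of the costs of cell flows from $\ba$ to $\bb$, of any duration. It satisfies the triangle inequality. If $\ba$ and $\bb$ share a lattice, fast linear interpolation gives $d(\ba,\bb)\le\|\ba-\bb\|_*$. By mollification, $d$ therefore extends to periodic $L^2$ fields with the same properties. We write $\ba\sim\bb$ if $d(\ba,\bb)=d(\bb,\ba)=0$.

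The next lemma is a known approximation property \cite{BG}. We include its short proof. Let $\nabla^\perp=(-\partial_2,\partial_1)$.

\begin{lemma}\label{lem:stir}
Let $\theta_0,\theta_1$ be equimeasurable $L^2$ functions on an open rectangle $O$. There is $\Psi\in C_c^\infty(O\times(0,1))$ such that the flow of $\nabla^\perp\Psi$ carries $\theta_0$ as close to $\theta_1$ in $L^2$ as we wish.
\end{lemma}
\begin{proof}
Replace both functions by their averages on a fine grid. Increasing rearrangement is a contraction in $L^2$, so some permutation of the cells brings the first step function close to the second. It thus suffices to exchange two adjacent cells up to a set of small measure. After an affine change of variables their union is $(-1,1)^2$. Let $N=(y_1^{2k}+y_2^{2k})^{1/k}$. The field $\nabla^\perp N$ is odd and homogeneous of degree one. All its orbits have the same period, and after half a period its flow is $\by\mapsto-\by$. Take $k$ large and multiply the field by a cutoff function of $N$, supported in $(0,1)$ and equal to one on most of that interval.
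\end{proof}

\begin{lemma}\label{lem:cell}
If $\bW,\bW':\T\to\be_2^\perp$ have zero mean and $\|\bW\|_*=\|\bW'\|_*$, then $\bW(y_2)\sim\bW'(y_2)$.
\end{lemma}
\begin{proof}
For $U\in L^2(\T)$ and $\theta\in L^2(\T^2)$ of zero mean, write $[U,\theta]=(U(y_2),0,\theta(y_1,y_2))$. In a flow independent of $y_3$, the third component needs no force if it is transported by the first two.

\emph{Step 1. If $\theta_0$ and $\theta_1$ are equimeasurable on almost every line $y_2=\mathrm{const}$, then $[U,\theta_0]\sim[U,\theta_1]$.}
By continuity we may assume that $U$ is a step function, equal to $U_i$ on intervals $J_i$. On each rectangle $(0,1)\times J_i$ take a stream function $\Psi_i$ from Lemma \ref{lem:stir}. Mollify $\theta_0$, and mollify $U$ so slightly that it still equals $U_i$ on the support of $\Psi_i$. For $0\le s\le\tau$, transport $\theta_0$ by
\[
(U,0)+\tau^{-1}\sum_i\nabla^\perp\Psi_i(y_1-U_is,\,y_2,\,s/\tau).
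\]
With zero pressure the force is $O(\tau^{-2})$, so the cost is $O(\tau^{-1})$. By Dirichlet's approximation theorem we can let $\tau\to\infty$ with every $\tau U_i\to0$ modulo one. The final third component is then close to $\theta_1$, since the thin invariant layers in which $U$ was changed contribute little to the $L^2$ norm.

\emph{Step 2. If $\theta_0$ and $\theta_1$ are equimeasurable on $\T^2$, then $[U,\theta_0]\sim[U,\theta_1]$.}
We first show, for smooth $U$, $\theta$ and $\Psi\in C^\infty(\T^2)$, that
\begin{equation}\label{orr}
d\big([U,\theta],[U,\theta-\delta\nabla^\perp\Psi\cdot\nabla\theta]\big)=o(\delta)\qquad\text{as }\delta\downarrow0 .
\end{equation}
Let $0\le\zeta\in C_c^\infty(-2,2)$ equal one on $[-1,1]$. For large $L$ put
\[
a(y_2,s)=\frac{c(y_2)\,\zeta(s/L)}{1+U'(y_2)^2s^2},
\]
where the smooth function $c$ is determined by $\int a\,ds=1$. Restricting this integral to $|s|\le\min(L,1/|U'|)$ shows that
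\begin{equation}\label{cbound}
c\le\max(1/L,|U'|)\le L^{-1}(1+U'^2L^2)^{1/2}.
\end{equation}
For a large integer $N$ let $\Theta_s(\by)=(N(y_1-U(y_2)s),y_2)$. For $|s|\le2L$ we use the planar velocity $(U,0)+\delta\bz$, where
\[
\bz=N^{-1}\nabla^\perp\big[(a\Psi)\circ\Theta_s\big]=a\,(\partial_1\Psi\circ\Theta_s)\,(U's,1)-N^{-1}\big(\partial_2(a\Psi)\circ\Theta_s,\,0\big).
\]
It transports $\vartheta_s\circ\Theta_s$, provided that $\partial_s\vartheta+\delta\nabla^\perp(a\Psi)\cdot\nabla\vartheta=0$. If $\vartheta_{-2L}=\theta$, then $\vartheta_{2L}=\theta-\delta\nabla^\perp\Psi\cdot\nabla\theta+O(\delta^2)$. By Step 1, composition with $\Theta_{\pm2L}$ at the two ends costs nothing.

The force is $O(\delta^2)$ plus $\delta$ times
\[
(\partial_s+U\partial_1)\bz+(U'z_2,0)=(\partial_1\Psi\circ\Theta_s)\big[\partial_sa\,(U's,1)+(2aU',0)\big]+O(N^{-1}).
\]
A component $b(y_2,s)(1,-U's)$ of the bracket contributes $\nabla(N^{-1}b\,\Psi\circ\Theta_s)+O(N^{-1})$ and is absorbed by the pressure. By \eqref{cbound}, the orthogonal component has length
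\[
\frac{|\partial_s[a(1+U'^2s^2)]|}{(1+U'^2s^2)^{1/2}}=\frac{c\,|\zeta'(s/L)|}{L(1+U'^2s^2)^{1/2}}\le\frac{C}{L^2}.
\]
The left side of \eqref{orr} is thus at most $\delta(C/L+C_L/N)+C_{L,N}\delta^2$. Letting $\delta\to0$, then $N\to\infty$, then $L\to\infty$ proves \eqref{orr}.

Now let a smooth $\theta_r$, $0\le r\le1$, be transported by a smooth field $\nabla^\perp\Psi_r$. The function $r\mapsto d([U,\theta_0],[U,\theta_r])$ is Lipschitz, and by \eqref{orr} its upper right derivative is nonpositive. It therefore vanishes. Lemma \ref{lem:stir} and continuity give Step 2.

\emph{Step 3.} Regard a profile as a random vector in the plane $\be_2^\perp$. Step 2 can be applied in any orthonormal frame of this plane, first to one component and then to the other. Hence two profiles are equivalent whenever, in some frame, their corresponding components have the same laws.

Let $X,Y$ be the components of $\bW$. Replace $\bW$ by a profile with independent components of the same laws, and turn the frame through $45^\circ$. After $n$ such rounds, each component has the law of $2^{-n/2}\sum_{i=1}^{2^n}\pm\xi_i$, where the $\xi_i$ are independent, half of them distributed as $X$ and half as $Y$. By the central limit theorem these laws converge to the centered Gaussian of variance $\frac12\|\bW\|_*^2$. Their second moments are constant, so the increasing rearrangements of the components converge in $L^2$. An isotropic Gaussian has the same marginals in every frame. It follows that $\bW$ is equivalent to a profile with isotropic Gaussian law and the same norm. So is $\bW'$.
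\end{proof}

We need to change the wave vector as well. Because conversions will occur simultaneously at many points of $\Omega$, we also need a common bound for their forces at each instant.

\begin{lemma}\label{lem:uniform}
Consider a family of pairs of smooth plane waves $\bW(\bk\cdot\by)$, $\bW'(\bk'\cdot\by)$. Assume that $(\bk,\bk')$ ranges in a compact set of linearly independent pairs, and that the profiles range in a compact subset of $L^2(\T)$. For every $\epsilon>0$ there are $\tau>0$, an interval $J\subset[0,\tau]$ of length one, and a bounded function $b\ge0$ with $\int_0^\tau b\le\epsilon$, such that each pair is joined by a cell flow on $[0,\tau]$ with
\begin{equation}\label{common}
\|\bF(s)\|_*\le b(s)+\big|\|\bW\|_*-\|\bW'\|_*\big|\,1_J(s).
\end{equation}
\end{lemma}
\begin{proof}
Let $\be$ be a unit vector orthogonal to $\bk$ and $\bk'$, and let $\theta_*(\sigma)=\sqrt2\cos2\pi\sigma$. Let $M$ be $|\bk|$ times the rotation that takes $\bk/|\bk|$ to $\be_2$ and $\be$ to $\be_3$. If $\bU$ is a cell flow with force $\bF$, then $M^{-1}\bU(M\by,s)$ is a cell flow with force $M^{-1}\bF(M\by,s)$. This transformation does not change the time variable.

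Choose a finite $\epsilon$-net $\bW_1,\dots,\bW_n$ for the profiles $M\bW$. Lemma \ref{lem:cell} gives cell flows from $\bW_i(y_2)$ to $\|\bW_i\|_*\theta_*(y_2)\be_3$ of cost at most $\epsilon/n$. Plane waves are steady, so we may give these flows a common duration. Interpolate linearly in unit time from $\bW$ to the nearest $M^{-1}\bW_i$, which requires a force $O(\epsilon)$, and then run the transformed $i$th flow. Its force is bounded by $C\sum_i\|\bF_i(s)\|_*$, whose integral is $O(\epsilon)$. We arrive at $a\,\theta_*(\bk\cdot\by)\be$ with $a=\|\bW\|_*+O(\epsilon)$. In the same way we can go from $a'\theta_*(\bk'\cdot\by)\be$, with $a'=\|\bW'\|_*+O(\epsilon)$, to $\bW'(\bk'\cdot\by)$.

It remains to join the two intermediate waves. Use $(\sigma_1,\sigma_2)=(\bk\cdot\by,\bk'\cdot\by)\in\T^2$ as coordinates on $\be^\perp$. By Lemma \ref{lem:stir}, one fixed incompressible flow in these coordinates carries $\theta_*(\sigma_1)$ to within $\epsilon$ of $\theta_*(\sigma_2)$. Run it over a long time $\tau_1$, transporting the component along $\be$. The force is $O(\tau_1^{-2})$ uniformly in the family. Then interpolate linearly to $a'\theta_*(\sigma_2)\be$ over a unit interval $J$. The nonlinear term vanishes during this interpolation, so the force is at most $|a-a'|+C\epsilon$. Replacing $\epsilon$ by a small multiple of itself gives \eqref{common}.
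\end{proof}

\subsection{Modulated waves}
Brackets $\av{\cdot}$ denote the mean over $\sigma\in\T$, and $\partial_\sigma^{-1}$ denotes the primitive with zero mean. Let $K\subset\Omega$ be the closure of a smooth bounded open set. Let $\bv$ be smooth and divergence-free, and let $\psi$ solve $\partial_t\psi+\bv\cdot\nabla\psi=0$ with $\nabla\psi\ne0$ on $K$. Let $\bW(\bx,t,\sigma)$ be smooth and supported in the interior of $K$, with $\av{\bW}=0$ and $\bW\cdot\nabla\psi=0$. The associated \emph{modulated wave} is
\begin{equation}\label{wave}
\bz=\lambda^{-1}\curl\Big[\frac{\partial_\sigma^{-1}\bW\times\nabla\psi}{|\nabla\psi|^2}(\bx,t,\lambda\psi)\Big]=(\bW+\lambda^{-1}\bW_1)(\bx,t,\lambda\psi).
\end{equation}
Here $\bW_1$ is the curl of the bracket at fixed $\sigma$, so that $\bW_1\cdot\nabla\psi=-\partial_\sigma^{-1}\dv\bW$. Spatial derivatives of profiles are always taken at fixed $\sigma$. If $\nu\lambda^2=\kappa$ is fixed, direct substitution gives
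\begin{equation}\label{WKB}
\begin{aligned}
&\partial_t\bz+(\bv+\bz)\cdot\nabla\bz+\bz\cdot\nabla\bv-\nu\Delta\bz\\
&\qquad=\dv\av{\bW\otimes\bW}+\big(\partial_t\bW+\bG[\bv,\bW,\nabla\psi]\big)(\bx,t,\lambda\psi)+O(\lambda^{-1}),
\end{aligned}
\end{equation}
where
\begin{align*}
\bG[\bv,\bW,\bk]={}&(\bv+\bW)\cdot\nabla\bW+\bW\cdot\nabla\bv-(\partial_\sigma^{-1}\dv\bW)\,\partial_\sigma\bW\\
&-\dv\av{\bW\otimes\bW}-\kappa|\bk|^2\partial_\sigma^2\bW .
\end{align*}
Integration by parts in $\sigma$ gives $\av{\bG}=0$ and
\begin{equation}\label{Genergy}
\av{\bW\cdot\bG}=\dv\av{\tfrac12|\bW|^2(\bv+\bW)}+\av{\bW\otimes\bW}:\nabla\bv+\kappa|\bk|^2\av{|\partial_\sigma\bW|^2}.
\end{equation}
A term $\pi(\bx,t,\lambda\psi)\nabla\psi$ with $\av{\pi}=0$ is the gradient of $\lambda^{-1}(\partial_\sigma^{-1}\pi)(\bx,t,\lambda\psi)$ up to $O(\lambda^{-1})$. So only the part of $\partial_t\bW+\bG$ orthogonal to $\nabla\psi$ requires a force.

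\begin{lemma}\label{lem:switch}
Let $\bz^\pm$ be modulated waves for $t\ge t_*$, with the same $\bv$, with profiles $\bW^\pm$, and with phases $\psi^\pm$ whose gradients are linearly independent on $K$. Put $a^\pm=\av{|\bW^\pm(t_*)|^2}^{1/2}$. For every $\epsilon>0$ there is $\tau>0$ with the following property. For all large $\lambda$ there is a divergence-free field $\bz$ on $[t_*,t_*+\tau/\lambda]$, supported in $K$, continuous and piecewise smooth in time, which equals $\bz^-$ at the initial time and $\bz^+$ at the final time. It satisfies $\nabla^i\bz=O(\lambda^i)$ for $i=0,1,2$ and
\begin{equation}\label{switch}
\int_{t_*}^{t_*+\tau/\lambda}\big\|\PP\big(\partial_t\bz+(\bv+\bz)\cdot\nabla\bz\big)\big\|\,dt\le\|a^--a^+\|+\epsilon .
\end{equation}
\end{lemma}
\begin{proof}
For $\bx'\in K$, freeze the profiles and the gradients $\bk^\pm=\nabla\psi^\pm$ at $(\bx',t_*)$. Lemma \ref{lem:uniform} applies to this family and gives $\tau,b,J$, and for each $\bx'$ a cell flow $(\bU,P)$ with force $\bF$. Its periodic vector potential $\mathbf A=\curl(-\Delta)^{-1}\bU$ does not depend on the choice of lattice, so it is continuous in $s$. Let $\be$ be a unit vector orthogonal to $\bk^\pm$. Define a map $\bY(\bx,t)$, transported by $\bv$, by
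\[
\bk^\pm\cdot\bY=\psi^\pm,\qquad \be\cdot\bY(\bx,t_*)=\be\cdot\bx .
\]
Then $D\bY(\bx',t_*)=\bI$. For a cutoff $0\le\chi\le1$ supported near $\bx'$, and $s=\lambda(t-t_*)$, put $\tilde\bz=\lambda^{-1}\curl[\chi\mathbf A(\lambda\bY,s)]$. We have
\begin{align*}
\tilde\bz&=\chi\bU+O(|D\bY-\bI|)+O(\lambda^{-1}),\\
\lambda^{-1}\big[\partial_t\tilde\bz+(\bv+\tilde\bz)\cdot\nabla\tilde\bz+\nabla(\chi P)\big]&=\chi\bF+(\chi^2-\chi)\bU\cdot\nabla_\by\bU\\
&\qquad+O(|D\bY-\bI|)+O(\lambda^{-1}),
\end{align*}
with the cell fields evaluated at $(\lambda\bY,s)$. The constants in $O(|D\bY-\bI|)$ do not depend on $\chi$. Choose a ball about $\bx'$ on which $D\bY$ is invertible, these terms are at most $\epsilon/(1+\tau)$, and the profiles differ from their frozen values by at most $\epsilon$.

Finitely many such balls, with centers $\bx_i$, cover $K$. Choose cutoffs $\chi_i$ with disjoint supports in these balls and in $K$, such that $\sum\chi_i=1$ on $K$ outside a set of very small measure. The finitely many cell flows are already fixed, so the errors on this set can be made arbitrarily small in $L^2$. Let $\tilde\bz$ now denote the sum of the corresponding fields. As $\lambda\to\infty$,
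\[
\Big\|\sum_i\chi_i\bF_i(\lambda\bY_i,s)\Big\|^2\longrightarrow\sum_i\|\bF_i(s)\|_*^2\int\chi_i^2\,dV .
\]
By \eqref{common}, $\tilde\bz$ satisfies \eqref{switch} with $C\epsilon$ in place of $\epsilon$, where $C$ depends only on the volume of $K$.

On the first time interval of length $\lambda^{-2}$ we have $\|\tilde\bz-\bz^-\|\le C\epsilon$, and on the last we have $\|\tilde\bz-\bz^+\|\le C\epsilon$. Interpolate linearly in time between the two fields on each of these intervals. The derivative of the interpolation weight contributes $C\epsilon$ to \eqref{switch}, and all other terms contribute $O(\lambda^{-1})$.
\end{proof}

The next lemma provides profiles with prescribed stress, energy flux and dissipation.

\begin{lemma}\label{lem:profiles}
There is an absolute constant $c_0>0$ with the following property. Let a symmetric matrix $\Sigma$, a vector $\bq$ and a scalar $\delta>0$ be smooth on $K\times[0,T]$, with $\tr\Sigma=1$ and $|\Sigma-\bI/3|\le c_0$. Then there are a constant $\kappa>0$ and smooth profiles $\bZ_j(\bx,t,\sigma)\perp\be_j$, $j=1,2,3$, such that
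\begin{gather*}
\av{\bZ_j}=0,\qquad \av{|\bZ_j|^2}=1,\qquad \kappa\av{|\partial_\sigma\bZ_j|^2}=\delta,\\
\tfrac13\textstyle\sum_j\av{\bZ_j\otimes\bZ_j}=\Sigma,\qquad \tfrac13\sum_j\av{\tfrac12|\bZ_j|^2\bZ_j}=\bq .
\end{gather*}
\end{lemma}
\begin{proof}
The trace-free symmetric matrices that annihilate one of $\be_1,\be_2,\be_3$ span all trace-free symmetric matrices. For small $c_0$ we can therefore write $\Sigma=\frac13\sum\Sigma_j$, where $\Sigma_j$ is affine in $\Sigma$, annihilates $\be_j$, has trace one, and is at least $\frac14$ on $\be_j^\perp$. Also $\bq=\frac13\sum\bq_j$, where $\bq_j$ is $\frac32$ times the projection of $\bq$ on $\be_j^\perp$.

We build $\bZ_j$ from seven pieces with disjoint supports in $\T$. Fix $\alpha\in C_c^\infty(0,\frac17)$ with $\int\alpha=0$, $\int\alpha^2=\frac1{16}$ and $\int\alpha^3>0$. For each of the two coordinate vectors $\be\perp\be_j$, use translates of
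\[
M\alpha(M^2\sigma)\,\be\quad\text{and}\quad-M_0\alpha(M_0^2\sigma)\,\be,\qquad M=M_0+2\,\bq_j\cdot\be\big/\textstyle\int\alpha^3,
\]
where the constant $M_0\ge1$ is so large that $M\ge1$. These four pieces give the flux $\bq_j$ and the covariance $\frac18\bI$ on $\be_j^\perp$. The remainder of $\Sigma_j$ is positive definite on that plane, so it equals $\bc_1\otimes\bc_1+\bc_2\otimes\bc_2$ with smooth nonvanishing $\bc_i$. Add
\[
(\gamma_1\cos\vartheta+\gamma_3\sin\vartheta)\,\bc_1+\gamma_2\,\bc_2,
\]
where each bump $\gamma_i(\sigma)$ is odd about the midpoint of its interval and $\int\gamma_i^2=1$. All the required moments are now correct for any $\vartheta(\bx,t)$, and
\[
\av{|\partial_\sigma\bZ_j|^2}=X_j+|\bc_1|^2\sin^2\vartheta\int(\gamma_3'^2-\gamma_1'^2)\,d\sigma,
\]
with $X_j$ independent of $\vartheta$ and $\gamma_3$. Choose $\kappa$ so that $\delta/\kappa>X_j$ for all $j$. If $\gamma_3$ is sufficiently oscillatory, the remaining equation has a smooth solution $\vartheta\in(0,\pi/2)$.
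\end{proof}

\subsection{Construction of the viscous flows}

\begin{proposition}\label{prop:viscous}
Let $(\bv,\bS)$ be a Reynolds flow on $[0,T]$ with drag $\cF$. Let $E$ be smooth with $E'\le\cF$, and put $\Xi=\sup_t\big(\|\bS\|_1+|E-\frac12\|\bw\|^2|\big)$. For every $\epsilon>0$ and all sufficiently small $\nu$ there is a frictionless solution of \eqref{NS}, vanishing in a neighborhood of $B$ independent of $\nu$, such that for $0\le t\le T$
\begin{gather*}
\int_0^T\|\bff\|\,dt'\le\epsilon,\qquad \|\bu(t)-\bv(t)\|\le C\,\Xi^{1/2}+\epsilon,\\
\Big|\int_0^t\big(\nu\|\nabla\bu\|^2-\cF+E'\big)\,dt'\Big|\le\epsilon .
\end{gather*}
The constant $C$ is absolute.
\end{proposition}
\begin{proof}
We choose small parameters $\eta$, $\eta'$, $h$ and $\nu$, in that order.

\emph{Step 1. A local energy balance.}
Take a compactly supported stress $\tilde\bS$ within $\eta$ of $\bS$ in the norm \eqref{norm}, and let $\bS^\circ$ be its trace-free part. Let $O\Subset\Omega$ be a smooth connected open set containing its support. If $C_1$ is a large absolute constant, there is a smooth function $e\ge|\bS^\circ|/(2c_0)$, compactly supported in $O$, with
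\[
\int e\,dV=E-\tfrac12\|\bw\|^2+C_1(\Xi+\eta)+\sqr\eta\,(T-t).
\]
Indeed, take a close smooth majorant of $|\bS^\circ|/(2c_0)$ and add a positive multiple of a fixed bump. By \eqref{meanenergy}, for small $\eta$,
\begin{equation}\label{d0}
D_0(t):=-\int(\partial_te+\bS^\circ:\nabla\bv)\,dV=\cF-E'+\sqrt\eta+O(\eta)>0 .
\end{equation}
Fix $0\le\chi_0\in C_c^\infty(O)$ of integral one. Bogovskii's operator \cite[Chapter III]{Gal} gives a smooth field $\bQ$, compactly supported in $O$, with
\[
\partial_te+\dv(e\bv+\bQ)+\bS^\circ:\nabla\bv+D_0\chi_0=0 .
\]
Take $0\le\chi\in C_c^\infty(\Omega)$ equal to one on $O$, and take $K$ containing $\supp\chi$ in its interior. Put
\[
A=(2e+\eta'^2\chi^2)^{1/2},\qquad \bR=\bS^\circ+\tfrac13A^2\bI,\qquad D=D_0\chi_0+\eta'^2\chi^2 .
\]
The function $A$ is smooth. So are $\Sigma=\bR/A^2$, $\bq=\bQ/A^3$ and $\delta=D/A^2$, extended outside $O$ by $\bI/3$, $0$ and $1$. Lemma \ref{lem:profiles} gives $\kappa$ and $\bZ_j$. Define
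\begin{gather*}
\bR_j=A^2\av{\bZ_j\otimes\bZ_j},\qquad \bG_j=\bG[\bv,A\bZ_j,\be_j],\\
g_j=\av{\bZ_j\cdot\bG_j},\qquad \bar g=\tfrac13\textstyle\sum_jg_j .
\end{gather*}
Then $\frac13\sum\bR_j=\bR$, and \eqref{Genergy} gives $A(\partial_tA+\bar g)=\eta'^2\chi(\bv\cdot\nabla\chi+\chi)$. We have $A\ge\eta'\chi$, and $\partial_tA+\bar g$ is continuous and vanishes outside $\supp\chi$. Hence
\begin{equation}\label{amp}
|\partial_tA+\bar g|\le C_2\eta',
\end{equation}
where $C_2$ does not depend on $\eta'$.

\emph{Step 2. Splitting in time.}
Divide $[0,T]$ into steps $[t_n,t_{n+1}]$ of length $h$. On the $n$th step let $j=j(t)\in\{1,2,3\}$ be congruent to $n$ modulo three. Put
\[
\bv^h=\bv-\PP\dv\int_0^t(\bR_j-\bR)\,dt',\qquad A^h=A-\int_0^t(g_j-\bar g)\,dt' .
\]
Over three consecutive steps the integrands have integral $O(h^2)$. Both integrals are therefore $O(h)$, with all spatial derivatives. Here and below the constants may depend on the objects of Step 1. By Lemma \ref{lem:reg}, $\bv^h-\bv=O(h)$ in $H^1\cap L^\infty$. Apply Lemma \ref{lem:cut} to $\bv^h$. We obtain a field $\tilde\bv$ that vanishes near $B$, equals $\bv+O(h)$ in $L^2$, and satisfies
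\begin{equation}\label{meanforce}
\big\|\PP(\partial_t\tilde\bv+\tilde\bv\cdot\nabla\tilde\bv+\dv\bR_j)\big\|\le\eta+O(h).
\end{equation}
Near $K$ we have $\tilde\bv=\bv+O(h)$ and $\partial_t\tilde\bv=O(1)$, with any fixed number of spatial derivatives.

\emph{Step 3. The wave on one step.}
On the $n$th step let $\psi$ be transported by $\tilde\bv$, with $\psi(t_n)=x_j$. Let $\Pi$ be the orthogonal projection onto $(\nabla\psi)^\perp$, and put
\[
\bW^0=(A^h\bZ_j)(t_n),\qquad \bW=\Pi\big(\bW^0-(t-t_n)\bG_j(t_n)\big).
\]
On $K$ we have $\nabla\psi=\be_j+O(h)$ and $\bW=A\bZ_j+O(h)$, with derivatives in $\bx$ and $\sigma$. Hence $\bG[\tilde\bv,\bW,\nabla\psi]=\bG_j(t_n)+O(h)$. Since $\Pi(\partial_t\Pi)\Pi=0$ and $\Pi\bW^0=\bW^0+O(h)$, it follows that
\[
\Pi\big(\partial_t\bW+\bG[\tilde\bv,\bW,\nabla\psi]\big)=O(h),\qquad \dv\av{\bW\otimes\bW}=\dv\bR_j+O(h).
\]
Let $\bz$ be the modulated wave \eqref{wave} with $\lambda=(\kappa/\nu)^{1/2}$. Define
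\begin{equation}\label{udef}
\bu=\tilde\bv+\bz,\qquad \bff=\PP(\partial_t\bu+\bu\cdot\nabla\bu-\nu\Delta\bu).
\end{equation}
By \eqref{WKB}, \eqref{meanforce} and averaging in $\sigma$, as $\nu\to0$,
\begin{equation}\label{onstep}
\begin{gathered}
\|\bff\|\le\eta+O(h)+o(1),\qquad \|\bz\|^2=\|A\|^2+O(h)+o(1),\\
\nu\|\nabla\bu\|^2=\int D\,dV+O(h)+o(1).
\end{gathered}
\end{equation}

\emph{Step 4. Joining the steps.}
We compare the amplitudes $a^-$ and $a^+$ of the old and the new wave at $t_{n+1}$. We have $\bW(t_{n+1})=\bW^0+h\dot\bW+O(h^2)$, where $\dot\bW=\partial_t\bW(t_n)$. Evaluate the other quantities at $t_n$. The vector $(\partial_t\Pi)\bW^0$ is parallel to $\be_j$, so $\av{\bZ_j\cdot\dot\bW}=-g_j$. With $a=A^h-hg_j$ this gives
\[
a^2\le\av{|\bW^0+h\dot\bW|^2}\le a^2+h^2\av{|\dot\bW|^2}.
\]
Now $|\dot\bW|\le C(A+|\nabla A|+h)$. Since $A$ is smooth, nonnegative and compactly supported, $|\nabla A|^2\le CA$. As $A=a+O(h)$, we get $|\dot\bW|^2\le C(|a|+h)$. Treating the cases $|a|\le h$ and $|a|>h$ separately yields $a^-=|a|+O(h^{3/2})$. On the other hand, $a^+=|A^h(t_{n+1})|$, and $|\partial_tA^h+g_j|\le C_2\eta'$ by \eqref{amp}. Therefore
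\[
|a^--a^+|\le C_2\eta'h+O(h^{3/2})\qquad\text{on }K .
\]

The two phases have independent gradients for small $h$. At the beginning of each step after the first, replace $\bz$ in \eqref{udef} by the field of Lemma \ref{lem:switch}, with tolerance $h^2$. These switches last a total time $O(\lambda^{-1})$. During them, $\nu\|\nabla\bu\|^2$ and the terms of $\bff$ not appearing in \eqref{switch} are bounded independently of $\lambda$. Summing over the steps, we find
\[
\limsup_{\nu\to0}\int_0^T\|\bff\|\,dt\le T\eta+C_2T|K|^{1/2}\eta'+O(h^{1/2}).
\]
During a switch, $\|\bz\|$ changes by at most the left side of \eqref{switch}, because $\bv+\bz$ there is divergence-free. The other two estimates now follow from \eqref{d0}, \eqref{onstep} and the definitions of $A$ and $D$.

For fixed $\nu$, the field $\bu-\bV$ is continuous and piecewise smooth in time with values in every $H^k$. Extend it constantly beyond $[0,T]$ and mollify slightly in time. This changes each quantity above arbitrarily little and gives a frictionless solution.
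\end{proof}

\subsection{Conclusion}
Put $\epsilon_k=2^{-k}(1+\sup_{t\le k^2}E)^{-1}$. Apply Lemma \ref{lem:CI} repeatedly. At the $k$th stage use the tolerance $\epsilon_k^2$ and an interval that ends at $k^2$ and begins so early that $E\le\epsilon_k^2$ before it. We obtain Reynolds flows $(\bv_k,\bS_k)$ with drag $\cF$ such that, for all $t\le k^2$ in $I$,
\[
3\|\bS_k\|_1\le E-\tfrac12\|\bv_k-\bu_\phi\|^2\le\epsilon_k^2,\qquad \|\bv_{k+1}-\bv_k\|\le2\epsilon_k .
\]
Thus $\bv_k$ converges to some $\bu\in\bu_\phi+C(I;H)$, with $\|\bv_k-\bu\|\le4\epsilon_k$ for $t\le k^2$ and $\frac12\|\bu-\bu_\phi\|^2=E$.

Apply Proposition \ref{prop:viscous} to $(\bv_k,\bS_k)$ on $I\cap[-k,k^2]$ with $\epsilon=\epsilon_k$. It gives solutions for all $\nu\le\nu_k$. We may assume that $\nu_k\downarrow0$ and that these solutions vanish within distance $\sqrt{\nu_k}$ of $B$. Use them for $\nu_{k+1}<\nu\le\nu_k$. Properties (a), (b), (c) and the convergence of the dissipation in (d) are immediate. The convergence of the drag follows by integrating the first equality in \eqref{JA}. \qed

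\section{Proof of Theorem \ref{thm:main}}

We construct a Reynolds flow that satisfies \eqref{budget}. One stress, placed near $\bx_0$, starts the growth of $E$. A second one, which presses on the wall, sustains the drag.

\subsection{Linear wakes}
We use impulse variables \cite{Ose}. Call an impulse density $\bm$ a \emph{wake} of the stress $\bT$ if
\begin{equation}\label{wake}
\partial_t\bm+\bu_\phi\cdot\nabla\bm+\bm\cdot\nabla\bu_\phi=-\bh,\qquad \PP\bh=\PP\dv\bT .
\end{equation}
Since $\nabla\bu_\phi$ is symmetric, the operator on the left maps $\nabla q$ to $\nabla(\partial_tq+\bu_\phi\cdot\nabla q)$. So $\bw=\PP\bm$ solves the same equation up to a gradient. It follows that
\[
(\bv,\bS)=(\bu_\phi+\bw,\ \bT-\bw\otimes\bw)
\]
is a Reynolds flow, with drag $\cF=-\int\nabla\bu_\phi:\bT\,dV$. The conditions \eqref{budget} hold as soon as
\begin{equation}\label{budget2}
E'\le\cF,\qquad E>\tfrac72\|\bm\|^2+3\|\bT\|_1 .
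\end{equation}

\begin{lemma}\label{lem:strut}
Let $B$ be a smooth body or $B_\beta$, and let $\epsilon>0$. There is a time-independent stress $\bT_1$ with $-\int\nabla\bu_\phi:\bT_1\,dV=1$ and with the following property. If $F(t)\ge0$ is smooth, bounded and integrable at $-\infty$, then $F\bT_1$ has a wake $\bm_1$ with
\[
\|\bm_1(t)\|^2\le\epsilon\int_{-\infty}^tF^2\,dt' .
\]
\end{lemma}
\begin{proof}
Let $\bx_B$ be the centroid of $B$. For large $\Lambda$ take a bump $\chi\ge0$ of radius $\Lambda$, radial about $\bx_B+2\Lambda\be_1$, with $\int\chi\,\bu_\phi\cdot\be_1=1$ and $\|\chi\|^2\le C\Lambda^{-3}$.

A rigid motion $\bY$ tangent to $\partial B$ generates isometries of $B$, so $\bY(\bx_B)=0$. Hence $\int\chi\,\be_1\cdot\bY=0$ for every such $\bY$. By linear algebra there is a smooth function $\mu$ on $\partial B$, vanishing near $\bx_0$, with
\[
-\int_{\partial B}\mu\,\bY\cdot\bn\,dS=\int_\Omega\chi\,\be_1\cdot\bY\,dV\qquad\text{for all rigid motions }\bY .
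\]
Extend $\bn$ as the gradient of the distance to $B$. Extend $\mu$ along the normals, with support in a thin collar, so that $\dv(\mu\bn)=0$ close to the wall. Since $\bn\cdot\nabla\bn=0$, the field $\bh_1=\chi\be_1-\dv(\mu\,\bn\otimes\bn)$ has compact support in $\Omega$. It is orthogonal to rigid motions. Put
\[
\bT_1=\mu(\bn\otimes\bn-\bI)+\mathcal R\bh_1,\qquad\text{so that}\quad\dv\bT_1=\chi\be_1-\nabla\mu .
\]
Near the wall $\bT_1\bn=0$. Multiplying by cutoff functions of the distance therefore shows that $\bT_1$ is a stress. Integration by parts gives $-\int\nabla\bu_\phi:\bT_1=1$.

Solve \eqref{wake} with $\bh=F\chi\be_1$ by Duhamel's formula from $t=-\infty$. Along the trajectories of $\bu_\phi$ issuing from $\supp\chi$ we have $\dot x_1\ge\frac12$, and every derivative of $\bu_\phi$ is integrable in time, uniformly in $\Lambda$. The propagated source is thus uniformly bounded in each $H^k$, and $\bm_1$ is an impulse density. Along a trajectory $\bx(t)$,
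\[
|\bm_1(\bx(t),t)|\le C\int_{-\infty}^tF(t')\chi(\bx(t'))\,dt' .
\]
A trajectory spends a time at most $4\Lambda$ in $\supp\chi$. The Cauchy--Schwarz inequality and incompressibility give $\|\bm_1(t)\|^2\le C\Lambda\|\chi\|^2\int_{-\infty}^tF^2$. Take $\Lambda$ large.
\end{proof}

\subsection{The potential flow past $B_\beta$}
For the unit ball, $\phi=x_1(1+\frac12|\bx|^{-3})$. The only stagnation points are $\pm\be_1$, where $\phi=\pm\frac32$. At $\bx_0$ we have $\phi=0$ and $\bu_\phi=\frac32\be_1$. Also $u_\phi^\ell=3\ell x_1/|\bx|^2$.

The bounds of Lemma \ref{lem:reg} are uniform as $\varsigma\to0$. By compactness and uniqueness, the flow past $B_\beta$ converges to the flow past the ball uniformly, and in $C^1$ away from $\bx_0$, when the domains are identified by a radial map. Fix a small ball $N_0$ about $\bx_0$, then a thin collar $\{\ell<\ell_0\}$, then small balls $N_\pm$ about $\pm\be_1$ whose parts in $\Omega$ lie in the collar. For all sufficiently small $\varsigma$ we then have, in $\bar\Omega$,
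\begin{equation}\label{facts}
\begin{gathered}
\bu_\phi\cdot\be_1\ge1\ \text{ and }\ \phi>-1\ \text{ on }N_0,\qquad \phi<-1\ \text{ on }N_-,\\
u_\phi^\ell\ge\ell\ \text{ on }N_+,\qquad |\bu_\phi|\ge c>0\ \text{ outside }N_+\cup N_- .
\end{gathered}
\end{equation}
Fix such a $\varsigma$. From now on constants may depend on it.

\begin{lemma}\label{lem:strain}
For every small $r>0$ there are a ball $O_r\subset N_0$ of radius $r^7$, at distance comparable to $r^3$ from $B$, and a unit vector $\bxi_r$ such that
\begin{equation}\label{strain}
-\nabla\bu_\phi:\bxi_r\otimes\bxi_r\ge c\,|\log r|^\beta\qquad\text{on }O_r .
\end{equation}
Every forward trajectory of $\bu_\phi$ from $O_r$ stays at distance at least $cr^3$ from $B$, and along it
\begin{equation}\label{traj}
\int_0^\infty|\nabla\bu_\phi|\,dt\le C|\log r| .
\end{equation}
\end{lemma}
\begin{proof}
Let $\gamma(\vartheta)$ be the point of $\partial B$ in the direction $(\sin\vartheta,0,\cos\vartheta)$. By \eqref{body}, the normal at $\gamma(r)$ has $n_2=0$ and $n_1\ge cr|\log r|^\beta$. The field $\bu_\phi$ is tangent to the wall, and $\bu_\phi(\bx_0)$ has first component at least one and third component zero. Taking the scalar product with that normal gives
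\[
|\bu_\phi(\gamma(r))-\bu_\phi(\bx_0)|\ge cr|\log r|^\beta .
\]
The curve $(1+r^3)\gamma(\vartheta)$, $0\le\vartheta\le r$, has length $O(r)$ and lies at distance comparable to $r^3$ from $B$. By H\"older continuity, the values of $\bu_\phi$ at its ends differ from the two values above by $O(r^{3/2})$. So $|\nabla\bu_\phi|\ge c|\log r|^\beta$ at some point of the curve. As $\nabla\bu_\phi$ is symmetric and trace-free, it has an eigenvalue below $-c|\log r|^\beta$ there. Interior estimates for harmonic functions give $\nabla^2\bu_\phi=O(r^{-6})$ nearby, and \eqref{strain} follows.

Along a trajectory, $\dot\phi=|\bu_\phi|^2$. By \eqref{facts}, a trajectory from $O_r$ never enters $N_-$. Outside $N_+$, it spends a bounded time in each set $\{k\le\phi\le k+1\}$. Let $N_0'$ be the ball concentric with $N_0$ of half its radius. Outside $N_0'$ we have $|\nabla\bu_\phi|\le C(1+|\phi|)^{-2}$, and $\varpi$ is bounded in the collar. The number of passages through $N_0$ that reach $N_0'$ is bounded, since each takes a definite time. On each passage $\dot x_1\ge1$ and $|\nabla\bu_\phi|+\varpi\le C|x_1|^{-1/2}$. Consequently the time integral of $|\nabla\bu_\phi|$ outside $N_+$ is bounded, and so is that of $\varpi$ in the collar outside $N_+$.

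By \eqref{normal}, the function $\log\min(\ell,\ell_0)$ therefore decreases by a bounded total amount outside $N_+$. In $N_+$ it increases at rate at least one. Hence $\ell\ge cr^3$ for all time, and the time spent in $N_+$ is at most $C|\log r|$. This proves \eqref{traj}.
\end{proof}

\subsection{Growth from zero}
Put $a=3/(\beta-1)$, so that $a\beta=a+3$. Let $T>0$ be small. Let $0\le\zeta(t)\le1$ be smooth, equal to one for $t\le T/2$ and to zero for $t\ge T$. Define $E_0$ by
\[
E_0'=(a+1)\,\zeta\,t^{-a-2}E_0,\qquad E_0(t)=\exp(-t^{-a-1})\ \text{ for }t\le T/2 .
\]
Then $E_0$ is nondecreasing, $E_0\le\exp(-t^{-a-1})$, and $E_0$ equals a constant $E_*>0$ for $t\ge T$.

For large integers $j$, apply Lemma \ref{lem:strain} with $r=e^{-j}$. Let $\bxi_j$ be the resulting vector, and let $\chi_j\ge0$ be a standard bump of integral one in the resulting ball. Choose $0\le\vartheta\in C_c^\infty(-1,1)$ with $\sum_j\vartheta(\cdot-j)=1$, and put
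\[
\bT_0=\frac{\zeta E_0}{12}\sum_j\vartheta(t^{-a}-j)\,\chi_j\,\bxi_j\otimes\bxi_j .
\]
At time $t$ only indices with $|j-t^{-a}|<1$ occur. For small $T$, \eqref{strain} gives
\begin{equation}\label{T0}
\|\bT_0\|_1\le\frac{E_0}{12},\qquad \cF_0:=-\int\nabla\bu_\phi:\bT_0\,dV\ge c\,\zeta\,t^{-a-3}E_0\ge2E_0' .
\end{equation}

On the time support of the $j$th term, $E_0\le\exp(-(j-1)^{1+1/a})$, which is smaller than every exponential in $j$. Each derivative of this term costs at most a factor $e^{Cj}$. So the series converges with all derivatives, and $\bT_0$ is a stress on $[0,\infty)$.

Let $\bm^{(j)}$ solve \eqref{wake}, with zero initial value, when $\bh$ is the divergence of the $j$th term. By Lemma \ref{lem:strain}, its support stays at distance $ce^{-3j}$ from $B$, and there $|\nabla^k\bu_\phi|\le C_ke^{3kj}$. Differentiate \eqref{wake} and integrate along trajectories, using \eqref{traj}. By induction on the order, on a bounded time interval each derivative of $\bm^{(j)}$ is at most $C\exp(Cj-(j-1)^{1+1/a})$. The supports lie in a common bounded set. Hence $\bm_0=\sum_j\bm^{(j)}$ is an impulse density and a wake of $\bT_0$. Duhamel's formula, incompressibility and \eqref{traj} also give, for all $t\ge0$ and small $T$,
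\begin{equation}\label{m0}
\|\bm_0(t)\|\le\int_0^{\min(t,T)}\exp(Cs^{-a})\,E_0(s)\,ds\le E_0(t)^{3/4},
\end{equation}
because $\exp(Cs^{-a})E_0(s)^{1/4}\le1$ for $s\le T$. We also take $T$ so small that $7E_*^{1/2}\le\frac14$.

\subsection{Conclusion}
Take $\bT_1$ from Lemma \ref{lem:strut}, and then choose $\gamma>0$, with
\begin{equation}\label{choice}
7\epsilon\cF_*\le\frac{1-\theta}4,\qquad 3\gamma\|\bT_1\|_1\le\frac{1-\theta}4 .
\end{equation}
Let $\varphi$ be smooth on $(0,\infty)$, with $0<\varphi(y)\le\min(\gamma y,\cF_*)$, equal to $\gamma y$ for small $y$ and to $\cF_*$ for large $y$. Let $0\le\zeta_1(t)\le1$ be smooth, equal to zero for $t\le T$ and to one for $t\ge T+1$. Solve
\[
Y'=\zeta_1\varphi(Y),\qquad Y(0)=E_*,
\]
and put $F=Y'$. Then $F=0$ for $t\le T$, and $F=\cF_*$ for large $t$. Let $\bm_1$ be the wake of $F\bT_1$, and define
\[
\bT=\bT_0+F\bT_1,\qquad \bm=\bm_0+\bm_1,\qquad E=E_0+(1-\theta)(Y-E_*).
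\]
By \eqref{m0} and \eqref{choice},
\[
\tfrac72\|\bm\|^2\le7E_0^{3/2}+7\epsilon\cF_*(Y-E_*)\le\tfrac14E .
\]
Also $3\|\bT_0\|_1\le\frac14E$ by \eqref{T0}. When $F\ne0$ we have $E_0=E_*$, and so $3F\|\bT_1\|_1\le\frac14(1-\theta)Y\le\frac14E$. The drag is $\cF=\cF_0+F$, and
\[
\cF-E'=\cF_0-E_0'+\theta F\ge E_0'+\theta F\ge0 .
\]
Thus \eqref{budget2} holds for $t>0$, and Theorem \ref{thm:realize} gives a frictionless inviscid limit with $\cD=\cF-E'$. We have $E(0)=0$, while for $t>0$ each of $E(t)$, $\int_0^t\cF$ and $\int_0^t\cD$ is at least $E_0(t)>0$. For large $t$, $\cF=\cF_*$ and $\cD=\theta\cF_*$. \qed

\section{Proof of Theorem \ref{thm:smooth}}

The discussion of wakes and Lemma \ref{lem:strut} apply to every smooth body. Choose $\bT_1$, $\gamma$ and $\varphi$ as in \eqref{choice} and the lines after it. Let $Y$ solve
\[
Y'=\varphi(Y)\ \text{ on }\R,\qquad Y(0)=1 .
\]
Then $Y$ is a positive multiple of $e^{\gamma t}$ for large negative $t$. The function $F=Y'$ satisfies $\int_{-\infty}^tF=Y$ and equals $\cF_*$ for large positive $t$. Put $\bT=F\bT_1$ and $E=(1-\theta)Y$, and let $\bm$ be the wake given by Lemma \ref{lem:strut}. The drag is $\cF=F$, and
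\[
\cF-E'=\theta F>0,\qquad \tfrac72\|\bm\|^2+3\|\bT\|_1\le\big(\tfrac72\epsilon\cF_*+3\gamma\|\bT_1\|_1\big)Y<E .
\]
So \eqref{budget2} holds on $\R$. Theorem \ref{thm:realize} gives a frictionless inviscid limit with drag $F$, dissipation rate $\theta F$, and $\|\bu-\bu_\phi\|^2=2(1-\theta)Y$. \qed

\begin{thebibliography}{99}

\bibitem{BSW} C.~Bardos, L.~Sz\'ekelyhidi Jr., and E.~Wiedemann. Non-uniqueness for the Euler equations: the effect of the boundary. \emph{Russian Math. Surveys}, 69:189--207, 2014.

\bibitem{BT} C.~Bardos and E.~S. Titi. Mathematics and turbulence: where do we stand? \emph{J. Turbul.}, 14(3):42--76, 2013.

\bibitem{BG} Y.~Brenier and W.~Gangbo. $L^p$ approximation of maps by diffeomorphisms. \emph{Calc. Var. Partial Differential Equations}, 16:147--164, 2003.

\bibitem{BDL} E.~Bru\`e and C.~De Lellis. Anomalous dissipation for the forced 3D Navier--Stokes equations. \emph{Comm. Math. Phys.}, 400:1507--1533, 2023.

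\bibitem{CB} C.~S. Campolina and J.~Bec. Boundary-layer detachment and infinite-Reynolds limit of two-dimensional wall-bounded flows. arXiv:2611.15239.

\bibitem{Che} A.~Cheskidov. Dissipation anomaly and anomalous dissipation in incompressible fluid flows. arXiv:2311.04182.

\bibitem{CL} A.~Cheskidov and X.~Luo. Sharp nonuniqueness for the Navier--Stokes equations. \emph{Invent. Math.}, 229:987--1054, 2022.

\bibitem{CP} A.~Cheskidov and Q.~Peng. Anomalous dissipation at Onsager-critical regularity. arXiv:2512.24568.

\bibitem{Chv} C.~Cheverry. Cascade of phases in turbulent flows. \emph{Bull. Soc. Math. France}, 134:33--82, 2006.

\bibitem{DS} S.~Daneri and L.~Sz\'ekelyhidi Jr. Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.}, 224:471--514, 2017.

\bibitem{DLS} C.~De Lellis and L.~Sz\'ekelyhidi Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.}, 195:225--260, 2010.

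\bibitem{Eyi} G.~L. Eyink. Josephson--Anderson relation and the classical d'Alembert paradox. \emph{Phys. Rev. X}, 11:031054, 2021.

\bibitem{EQ} G.~L. Eyink and H.~Quan. Weak-strong uniqueness and extreme wall events at high Reynolds number. arXiv:2502.00994.

\bibitem{Gal} G.~P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}. Springer, 2011.

\bibitem{GN} E.~Grenier and T.~T. Nguyen. $L^\infty$ instability of Prandtl layers. \emph{Ann. PDE}, 5:18, 2019.

\bibitem{HJ} J.~Hoffman and C.~Johnson. Resolution of d'Alembert's paradox. \emph{J. Math. Fluid Mech.}, 12:321--334, 2010.

\bibitem{Ise} P.~Isett. Nonuniqueness and existence of continuous, globally dissipative Euler flows. \emph{Arch. Ration. Mech. Anal.}, 244:1223--1309, 2022.

\bibitem{IO} P.~Isett and S.-J. Oh. On nonperiodic Euler flows with H\"older regularity. \emph{Arch. Ration. Mech. Anal.}, 221:725--804, 2016.

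\bibitem{Kato} T.~Kato. Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary. In \emph{Seminar on Nonlinear Partial Differential Equations}, pages 85--98. Springer, 1984.

\bibitem{Kel} J.~P. Kelliher. Observations on the vanishing viscosity limit. \emph{Trans. Amer. Math. Soc.}, 369:2003--2027, 2017.

\bibitem{Lie} G.~M. Lieberman. \emph{Oblique Derivative Problems for Elliptic Equations}. World Scientific, 2013.

\bibitem{Mae} Y.~Maekawa. On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane. \emph{Comm. Pure Appl. Math.}, 67:1045--1128, 2014.

\bibitem{MPP} D.~W. McLaughlin, G.~C. Papanicolaou, and O.~R. Pironneau. Convection of microstructure and related problems. \emph{SIAM J. Appl. Math.}, 45:780--797, 1985.

\bibitem{Orr} W.~M'F. Orr. The stability or instability of the steady motions of a perfect liquid and of a viscous liquid. Part I. \emph{Proc. Roy. Irish Acad. A}, 27:9--68, 1907.

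\bibitem{Ose} V.~I. Oseledets. On a new way of writing the Navier--Stokes equation. The Hamiltonian formalism. \emph{Russian Math. Surveys}, 44:210--211, 1989.

\bibitem{QE} H.~Quan and G.~L. Eyink. Weak-strong uniqueness and the d'Alembert paradox. arXiv:2502.00993.

\bibitem{SC} M.~Sammartino and R.~E. Caflisch. Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space. II. \emph{Comm. Math. Phys.}, 192:463--491, 1998.

\bibitem{Shn} A.~Shnirelman. On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid. \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles}, Exp. 13, 1--8, 1999.

\bibitem{VY} A.~F. Vasseur and J.~Yang. Boundary vorticity estimates for Navier--Stokes and application to the inviscid limit. \emph{SIAM J. Math. Anal.}, 55:3081--3107, 2023.

\end{thebibliography}
\end{document}
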